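\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Hyp}[Theorem]{Hypothesis}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\Z{\mathcal Z}
\def\y{\mathbf y}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Inertial manifolds in generic equations]
{Inertial manifolds in generic reaction diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic dissipative reaction diffusion equation
\begin{equation*}
\begin{aligned}
u_t+\beta(x)u-\Delta u&=f(x,u)+g(x),&&(t,x)\in[0,+\infty[\times\Omega,\\
u&=0,&&(t,x)\in[0,+\infty[\times\partial\Omega
\end{aligned}
\end{equation*}
has an inertial manifold. The set $\Omega$ is any bounded open subset of $\R^d$, in any dimension $d$. No spectral gap condition is imposed and the equation is not modified. More precisely, if the eigenvalues of the linearization at each equilibrium are nonresonant, then for every $k$ and $\mu$ the global attractor lies in a positively invariant $C^k$ manifold, diffeomorphic to a Euclidean space, which tracks all solutions at the rate $e^{-\mu t}$. Nonresonance holds for a residual set of pairs $(\beta,g)$. For the Allen-Cahn nonlinearity it holds for every $\beta$ and a residual set of $g$.
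\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the long time behaviour of the equation
\begin{equation}\label{eq}
\begin{aligned}
u_t+\beta(x)u-\Delta u&=f(x,u)+g(x),&&(t,x)\in[0,+\infty[\times\Omega,\\
u&=0,&&(t,x)\in[0,+\infty[\times\partial\Omega,
\end{aligned}
\end{equation}
where $\Omega\subset\R^d$ is bounded and open, $\beta$ and $g$ are bounded, and $f$ is smooth in $u$. When $f$ is dissipative, (\ref{eq}) has a global attractor $\A$ of finite Hausdorff dimension (see e.g. \cite{BV}). For $d=3$, Prizzi \cite{Pr} extended finite dimensionality to arbitrary compact invariant sets, allowing irregular and unbounded domains. Behind such estimates lies the expectation that, after a transient, (\ref{eq}) behaves like a system of ordinary differential equations. A bound on the dimension does not produce such a system. An \emph{inertial manifold} does. Following \cite{FST,Ro}, we mean by this a finite dimensional, positively invariant $C^1$ manifold containing $\A$, such that every solution approaches some solution on the manifold exponentially fast.

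The construction of Foias, Sell and Temam \cite{FST} requires a gap in the spectrum of $-\Delta$ which is large compared with the Lipschitz constant of $f$. Arbitrarily large gaps exist for $d=1$, where one can also treat nonlinearities depending on $u_x$ (see \cite{Ku}), but for $d\geq2$ they are known only in special geometries. Mallet-Paret and Sell \cite{MS} handled rectangles and the three dimensional cube by spatial averaging, Kwean \cite{Kw} some further polyhedra, and Prizzi and Rybakowski \cite{PR} thin domains close to spheres. For a general domain the existence problem has remained open, already for $d=2$ (see \cite{Ro,Ze}). There are also negative results. Normally hyperbolic inertial manifolds may fail to exist on the four dimensional cube \cite{MSS}, and abstract parabolic equations without gaps may have no inertial manifold at all \cite{EKZ}. Even when there are gaps, the classical manifolds are in general not $C^2$ \cite{CLS}. Kostianko and Zelik \cite{KZ} obtain $C^k$ manifolds by assuming arbitrarily large gaps and changing the nonlinearity outside the attractor.

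We assume nothing about the shape of $\Omega$, its boundary or its dimension. We only require that, at each equilibrium, no eigenvalue of the linearization be a sum of two or more eigenvalues. We then prove that (\ref{eq}) itself has inertial manifolds of any prescribed finite smoothness and with any prescribed rate of tracking (Theorem \ref{main}). Since the requirement is generically satisfied (Theorem \ref{generic}), the existence problem has a positive answer for generic equations on every bounded domain. We do not claim that our manifolds are normally hyperbolic or that they are graphs over a whole spectral subspace, and we do not estimate their dimension.

The classical constructions look for a manifold which follows the slowest modes everywhere. We drop this requirement, and build the manifold by descending through the energy levels, one equilibrium at a time. In order to pass an equilibrium smoothly, the manifold must arrive there with a larger dimension and must satisfy finitely many equations. The main point (Proposition \ref{thick}) is that the part already built can be enlarged so as to meet any such demand. At the equilibria of higher energy, the new directions are very fast modes. Along the unstable manifolds these modes are overtaken by tiny admixtures of slower ones, and we use the admixtures as controls.

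Several tools are borrowed. Dirichlet quotients go back to Agmon and Nirenberg \cite{AN}, and are used for inertial manifolds in \cite{CFNT,Ku}. The bound on the length of orbits is the simplest case of the {\L}ojasiewicz-Simon argument \cite{Si}. The local analysis follows Sternberg \cite{Ste}. That nonresonance can replace spectral dominance near a single fixed point is an idea of de la Llave \cite{Ll}.

Here is the plan of the paper. Section 2 contains the hypotheses and some linear estimates. In Section 3 we study invariant manifolds near one equilibrium. In Section 4 we show how to enlarge an invariant manifold under constraints, and in Section 5 we use this to build one which contains $\A$. In Section 6 we prove exponential tracking and obtain the main theorem. In Section 7 we show that generic dissipative equations satisfy our hypotheses.

\section{Notation, hypotheses and preliminaries}

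We fix a nonempty bounded open set $\Omega\subset\R^d$ and $\beta,g\in L^\infty(\Omega)$.

\begin{Hyp}\label{h1}
The function $f\colon\Omega\times\R\to\R$ is measurable in $x$ and $C^\infty$ in $u$, and $\partial_u^jf$ is bounded on $\Omega\times[-R,R]$ for all $j\geq0$ and $R>0$.
\end{Hyp}

Let $A$ be the operator $-\Delta$ with form domain $H^1_0(\Omega)$. The kernel of $e^{-tA}$ is dominated by the Gaussian kernel, and $e^{-tA}$ is a compact analytic semigroup in $L^p(\Omega)$, $1<p<\infty$ (see \cite{Da}). Take $p:=\max\{2,d\}$ and let $X^\alpha$ be the domain of $A^\alpha$ in $L^p(\Omega)$. Then $X^\alpha\subset L^\infty\cap H^1_0$ for $\alpha>1/2$. Our phase space is $X:=X^{3/4}$, with norm $\|\cdot\|$. Equation (\ref{eq}) generates a local semiflow $\pi$ in $X$, and $(t,u)\mapsto\pi^tu$ is $C^\infty$ for $t>0$ (see \cite[Sections 3.3, 3.4]{He}).

\begin{Hyp}\label{h2}
The semiflow $\pi$ is global, and it has a compact invariant set $\A$ which attracts the bounded subsets of $X$.
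\end{Hyp}

For an equilibrium $\phi$, let $\mu_1(\phi)\leq\mu_2(\phi)\leq\dots$ be the eigenvalues of the selfadjoint operator $A_\phi:=A+\beta-\partial_uf(\cdot,\phi)$.

\begin{Hyp}\label{h3}
For every equilibrium $\phi$, every $q\geq2$ and all indices $j,j_1,\dots,j_q$, not necessarily distinct,
\begin{equation}\label{nonres}
\mu_j(\phi)-\mu_{j_1}(\phi)-\dots-\mu_{j_q}(\phi)\neq0.
\end{equation}
\end{Hyp}

These three hypotheses are in force until the end of Section 6. Condition (\ref{nonres}) allows multiple eigenvalues but excludes the eigenvalue $0$. So the equilibria are hyperbolic and form a finite set $\mathcal E$. We write $W^u(\phi)$ and $W^s(\phi)$ for their unstable and stable sets. The energy
\[
E(u):=\int_\Omega\Big(\frac12|\nabla u|^2+\frac12\beta u^2-gu-\int_0^uf(x,s)\,ds\Big)dx
\]
satisfies $\frac d{dt}E(u)=-|u_t|_{L^2}^2$. Hence every full orbit in $\A$ converges to an equilibrium in each time direction. The attractor has arbitrarily small open positively invariant neighborhoods, and we fix a bounded one, $\mathcal U$.

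For $u,v\in\mathcal U$, the difference $\pi^tu-\pi^tv$ solves
\begin{equation}\label{lin}
h_t+Ah=V(t)h,\qquad V(t):=-\beta+\int_0^1\partial_uf\big(\cdot,s\pi^tu+(1-s)\pi^tv\big)\,ds.
\end{equation}
For $u=v$ this is the linearized equation. Since $V$ is bounded, solutions with data in $L^2$ belong to $X$ at positive times, and
\begin{equation}\label{smoothing}
\|h(t+1)\|\leq C|h(t)|_{L^2},\qquad \|h(t+s)\|\leq C\|h(t)\|\quad(0\leq s\leq1).
\end{equation}

\begin{Lemma}\label{length}
There is a constant $B$ such that, for all $u,v\in\mathcal U$,
\[
\sup_{t\geq0}|V(t)|_{L^\infty}+\int_0^\infty|V_t(t)|_{L^\infty}\,dt\leq B.
\]
\end{Lemma}
\begin{proof}
It suffices to bound $\int_0^\infty|u_t|_{L^\infty}dt$ for solutions in $\mathcal U$. For $t\leq1$ we have $|u_t|_{L^\infty}\leq C|u_t|_{X^{2/3}}\leq Ct^{-11/12}$ by \cite[Theorem 3.5.2]{He}. Since $u_t$ solves the linearized equation, by (\ref{smoothing}) it remains to bound $\int_1^\infty|u_t|_{L^2}dt$.

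Near $\phi\in\mathcal E$ we have $|u_t+A_\phi(u-\phi)|_{L^2}\leq C\|u-\phi\|\,|u-\phi|_{L^2}$. As $A_\phi$ is invertible, this gives
\[
|E(u)-E(\phi)|\leq C|u-\phi|_{H^1}^2\leq C|A_\phi(u-\phi)|_{L^2}^2\leq C|u_t|_{L^2}^2.
\]
For $t\geq1$ the solutions lie in a fixed compact set, so away from $\mathcal E$ the norm $|u_t|_{L^2}$ has a positive lower bound. Thus $\dist(E(u),E(\mathcal E))\leq C|u_t|^2_{L^2}$ for all $t\geq1$. Taking the energy as the variable of integration, we bound $\int_1^\infty|u_t|_{L^2}dt$ by the integral of $C\dist(s,E(\mathcal E))^{-1/2}$ over a fixed bounded interval, which is finite.
\end{proof}

For $h\neq0$ we set $\D(h):=|\nabla h|_{L^2}^2/|h|_{L^2}^2$, with $\D(h):=\infty$ if $h\notin H^1_0$.

\begin{Lemma}\label{quot}
Let $h$ solve (\ref{lin}), or the same equation with the time in $V$ reversed, on an interval $[s,t]$. If $h(s)\neq0$, then $h$ never vanishes, and
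\[
\D(h(t))\leq\D(h(s))+2B,\qquad\Big|\frac d{dt}\log|h|_{L^2}+\D(h)\Big|\leq B.
\]
\end{Lemma}
\begin{proof}
As long as $h\neq0$, put $\hat h:=h/|h|_{L^2}$ and $q:=\D(h)-\int_\Omega V\hat h^2$. Then $\frac d{dt}\log|h|_{L^2}=-q$ and
\[
q'=-2|(A-V-q)\hat h|_{L^2}^2-\int_\Omega V_t\hat h^2\leq|V_t|_{L^\infty}.
\]
All the assertions now follow from Lemma \ref{length}.
\end{proof}

We record three consequences. First, $\pi^t$ and $D\pi^t$ are injective on $\mathcal U$, and $\pi$ is a flow on $\A$. Second,
\begin{equation}\label{secant}
\D(u-v)\leq3B\qquad\text{for distinct }u,v\in\A,
\end{equation}
because otherwise $|\pi^tu-\pi^tv|_{L^2}$ would be unbounded as $t\to-\infty$. Third, let $v\in\A$ and $0\neq\ell\in X^*$. For $t>0$ the functional
\begin{equation}\label{adjoint}
\ell_t:=\ell\circ D\pi^t(\pi^{-t}v)
\end{equation}
is bounded on $L^2$. Regarded as a function, it solves the linearized equation with reversed potential. It is nonzero for small $t$, hence for all $t$. In particular, $D\pi^t$ has dense range at the points of $\A$.

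Many of our maps will depend on a large time $T$, which is either a parameter or a function of the point. Given $k$, we say that such a map has \emph{exponent} $\kappa\geq0$ if its derivatives of order at most $k$ are bounded by $Ce^{\kappa T}$. By the chain rule, the iterates of a map with bounded derivatives have an exponent. So does $\pi^T$, $T\geq1$, near $\A$. Products, compositions and implicit functions of maps with exponents have exponents as well, provided, in the last case, that the relevant partial derivative has a uniformly bounded inverse. \emph{The resulting exponent depends only on $k$ and on the given exponents, and not on the constants $C$.}

\begin{Lemma}\label{interp}
Let $\sigma_j$, $j\geq1$, be $C^k$ maps from an open subset of a Banach space into a Banach space. Suppose that $\|\sigma_j\|_{C^k}\leq Ce^{\kappa j}$ and $\|\sigma_{j+1}-\sigma_j\|_{C^0}\leq Ce^{-\nu j}$, where $\nu\geq k(\kappa+1)$. Then $\sigma_j$ converges locally in $C^{k-1}$.
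\end{Lemma}
\begin{proof}
At points whose distance from the boundary exceeds $\delta$, Taylor's formula along lines gives $\|D^i\sigma\|\leq C(\delta^{-i}\|\sigma\|_{C^0}+\delta^{k-i}\|\sigma\|_{C^k})$. For $\sigma=\sigma_{j+1}-\sigma_j$, $\delta=e^{-(\kappa+1)j}$ and $i<k$, the right hand side is $O(e^{-j})$.
\end{proof}

\section{Invariant manifolds near an equilibrium}

Whenever an equilibrium $\phi$ is fixed, as it is in this section, we write $\Lambda:=A_\phi$ and $\mu_j:=\mu_j(\phi)$, and we choose corresponding orthonormal eigenfunctions $e_j$. By smoothing, they span a dense subspace of $X$. Let $P_n$ be the $L^2$-orthogonal projection onto the span of $e_1,\dots,e_n$, and let $Q_n:=I-P_n$. We identify $P_nX$ with $\R^n$, so that $e^{-t\Lambda}$ is a linear flow on $\R^n$.

We need the following version of Sternberg's theorem \cite{Ste}; for stable equilibria of semiflows compare \cite{Bu}. We include a proof because $\pi^t$ is not invertible. This is the only place where we use more of Hypothesis \ref{h3} than hyperbolicity.

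\begin{Prop}\label{koop}
For all $j,k\geq1$ there is a real $C^k$ function $y_j$, defined near $\phi$, such that $y_j(\phi)=0$, $Dy_j(\phi)=\langle\cdot,e_j\rangle_{L^2}$, and $y_j(\pi^tu)=e^{-\mu_jt}y_j(u)$ as long as the orbit stays near $\phi$.
\end{Prop}
\begin{proof}
Let $X=X^u\oplus X^s$ be the splitting given by the negative and the positive eigenvalues. Choose smooth coordinates $(\xi,s)\in X^u\times X^s$, centered at $\phi$ and tangent to the identity, in which the local unstable and stable manifolds are $\{s=0\}$ and $\{\xi=0\}$. Let $\Pi=(\Pi_u,\Pi_s)$ be the map $\pi^1$ in these coordinates. For suitable norms and some $\theta<1$, we have $|\Pi_u(\xi,s)|\geq|\xi|$ and $\|\Pi_s(\xi,s)\|\leq\theta\|s\|$ on a small box about $0$. Put $\lambda:=e^{-\mu_j}$ and $\mathcal Ry:=y\circ\Pi-\lambda y$. We first prove the following statement by induction on $i\geq0$.

\smallskip
$(*_i)$ \emph{For every $L>i$ there is a $C^L$ germ $y$, with the required value and differential at $0$, such that the derivatives of $\mathcal Ry$ of order at most $L$ vanish at $0$, and $D_s^l\mathcal Ry(\xi,0)=0$ for $0\leq l<i$.}
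\smallskip

\emph{Step 1.} On the Banach space of continuous homogeneous polynomials of degree $q\geq2$ on $X$, the operator $h\mapsto h\circ e^{-\Lambda}$ is compact, because $e^{-\Lambda}$ is. If $h\circ e^{-\Lambda}=\lambda h$, then by (\ref{nonres}) the symmetric form associated with $h$ vanishes on all $q$-tuples of eigenfunctions, so $h=0$. By the Fredholm alternative, $h\mapsto h\circ e^{-\Lambda}-\lambda h$ is invertible. Starting from $\langle\cdot,e_j\rangle_{L^2}$ and removing the Taylor terms of $\mathcal Ry$ one degree at a time, we obtain $(*_0)$.

\emph{Step 2.} Fix $L$, and take $y$ as in $(*_i)$ with a much larger $L'$ in place of $L$. Let $\mathcal P$ be the space of continuous homogeneous polynomials of degree $i$ on $X^s$. Let $R(\xi)\in\mathcal P$ be the Taylor term of degree $i$ of $\mathcal Ry(\xi,\cdot)$ at $s=0$. Set $\Pi_0(\xi):=\Pi_u(\xi,0)$, and $\Gamma(\xi)h:=h\circ D_s\Pi_s(\xi,0)$ for $h\in\mathcal P$. The function $y(\xi,s)-h(\xi)(s)$ satisfies $(*_{i+1})$ if $h$ is a $\mathcal P$-valued $C^L$ germ, vanishing at $0$ with its derivatives up to order $L$, such that
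\begin{equation}\label{cohom}
\Gamma(\xi)h(\Pi_0\xi)-\lambda h(\xi)=R(\xi).
\end{equation}

Extend the germ $\Pi_0$ to a diffeomorphism of the finite dimensional space $X^u$ whose inverse is a contraction with bounded derivatives. Let $\kappa$ be an exponent of the iterates $\Pi_0^n$, $n\geq0$, for derivatives up to order $L$. As $\Gamma(0)$ is compact, we can choose $\rho>\kappa$ so that $e^\rho\Gamma(0)$ has no spectrum of modulus $\lambda$. Cut off $\Gamma-\Gamma(0)$ and $R$ outside a small ball. On the space of sequences $(h_n)_{n\in\mathbb Z}$ in $\mathcal P$ with norm $\sup_ne^{-\rho n}\|h_n\|$, consider the operator
\[
(h_n)\mapsto\big(\Gamma(\Pi_0^n\xi)h_{n+1}-\lambda h_n\big).
\]
It is invertible if $\Gamma$ is replaced by $\Gamma(0)$, by the spectral splitting of $\Gamma(0)$. Hence it is invertible when the ball is small. It depends smoothly on $\xi\neq0$, because the maps $\Pi_0^n$, $n\leq0$, have uniformly bounded derivatives, while $\Gamma(\Pi_0^n\xi)=\Gamma(0)$ for large $n$. If $L'$ is large enough, the flatness of $R$ at $0$ shows that $\xi\mapsto(R(\Pi_0^n\xi))_n$ is a $C^L$ map from $X^u\setminus\{0\}$ into the same space.

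Let $(h_n(\xi))_n$ be the preimage of this sequence and let $h:=h_0$. By uniqueness $h_n(\xi)=h(\Pi_0^n\xi)$, so (\ref{cohom}) holds. On a compact fundamental annulus $O$ of $\Pi_0$ we have $\|h\circ\Pi_0^{-n}\|_{C^L}\leq Ce^{-\rho n}$. Therefore $\|h\|_{C^L}\leq Ce^{(\kappa-\rho)n}$ on $\Pi_0^{-n}O$, $n\geq0$, and $h$ extends to $0$ as required. This proves $(*_{i+1})$.

\emph{Step 3.} Take $y$ as in $(*_i)$, with $i$ large. Let $\tilde R$ be the product of $\mathcal Ry$ and a cutoff function of $\xi$ with small support. Its derivatives of order at most $k$ are $O(\|s\|^{i-k})$. Define
\[
\tilde y:=y+\sum_{n\geq0}\lambda^{-n-1}\tilde R\circ\Pi^n,
\]
where a term is taken to be zero once the orbit has left the box. The terms are $C^k$, since $|\xi|$ does not decrease along orbits. Their $C^k$ norms are $O(\lambda^{-n}\theta^{(i-k)n}e^{\kappa'n})$, with $\kappa'$ independent of $i$. So for large $i$ the series converges in $C^k$. Moreover $D\tilde y(0)=Dy(0)$, and $\mathcal R\tilde y=0$ near $0$. Finally, set $y_j(u):=\int_1^2e^{\mu_jt}\tilde y(\pi^tu)\,dt$. The integrand is $1$-periodic in $t$ while the orbit stays near $\phi$, and the conclusion follows.
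\end{proof}

We write $\y_n:=(y_1,\dots,y_n)$. Then $\y_n\circ\pi^t=e^{-t\Lambda}\y_n$, and
\begin{equation}\label{chart}
u\mapsto\y_n(u)+Q_n(u-\phi)
\end{equation}
is a chart of $X$ at $\phi$, tangent to the identity.

Let $\Phi$ be a $C^k$ local flow, $k\geq2$, on a finite dimensional manifold $Y$. A map $\iota$ from an open subset of $Y$ to $X$ is \emph{equivariant} if it takes orbits of $\Phi$ to solutions of (\ref{eq}), with the same time parameter. Let $o$ be a rest point of $\Phi$. A \emph{tube of order $n$} over $(Y,o)$ is the germ at $(o,\phi)$ of a set
\begin{equation}\label{tube}
\Z=\{(b,u)\in Y\times X\mid P_n(u-\phi)=\zeta(b,Q_n(u-\phi))\},
\end{equation}
with $\zeta\in C^k$ and $\zeta(o,0)=0$, such that an orbit $(\Phi^tb,\pi^tu)$, $t\geq0$, which starts in $\Z$ remains in $\Z$ while it is near $(o,\phi)$. We use $b$ and $w:=Q_n(u-\phi)$ as coordinates on $\Z$. For example, $\{\y_n(u)=b\}$ is a tube over the linear flow on $\R^n$. We call it the \emph{standard tube}.

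\begin{Lemma}\label{contr}
Let $\Z$ be a tube of order $n$, with $\nu:=\mu_{n+1}-1>0$, and let $\epsilon>0$. Two orbits in $\Z$ which stay sufficiently near $(o,\phi)$ on $[0,T]$, $T\geq1$, satisfy
\[
\|w(T)-\tilde w(T)\|\leq Ce^{-\nu T}\|w(0)-\tilde w(0)\|+\epsilon\sup_{0\leq t\leq T}e^{-\nu(T-t)}|b(t)-\tilde b(t)|.
\]
The same estimate holds for infinitesimal variations of an orbit. Moreover, an orbit in $\Z$ which starts near $(o,\phi)$ stays near it as long as $b(t)$ stays near $o$.
\end{Lemma}
\begin{proof}
In an equivalent norm on $Q_nX$ we have $\|e^{-t\Lambda}\|\leq e^{-(\nu+2/3)t}$. For $1\leq t\leq2$ write $w(t)=W^t(b(0),w(0))$. The differential of $W^t$ at $(o,0)$ is $(\dot b,\dot w)\mapsto e^{-t\Lambda}\dot w$. So, on a small convex neighborhood, $\|D_wW^t\|\leq e^{-(\nu+1/3)t}$ and $\|D_bW^t\|$ is as small as we wish. Divide $[0,T]$ into intervals of length between $1$ and $2$, and sum a geometric series. The last assertion follows by comparison with the constant orbit.
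\end{proof}

In a tube of high order, incoming data extend smoothly across the equilibrium.

\begin{Prop}\label{lift}
Suppose that $o$ is hyperbolic and is not a source. There is $n_*$, depending only on $k$, on $\pi$ and on the germ of $\Phi$ at $o$, with the following property. Let $\Z$ be a $C^k$ tube of order $n\geq n_*$. Let $K\subset Y\setminus\{o\}$ be a compact set, possibly empty, with $\Phi^tK\to o$ uniformly as $t\to\infty$. Let $\iota_0$ be an equivariant $C^k$ germ along $K^+:=\bigcup_{t\geq0}\Phi^tK$. Assume that $\iota_0(b)\to\phi$ as $b\to o$ in $K^+$, and that at the points of $K^+$ near $o$ the germ of the graph of $\iota_0$ lies in $\Z$.

Then there is an equivariant $C^{k-1}$ map $\iota$, defined near $o$, with $\iota(o)=\phi$ and with graph in $\Z$, which has the same germ as $\iota_0$ at all points of $K^+$ near $o$.
\end{Prop}
\begin{proof}
Choose $C^k$ coordinates $(\xi,s)$ on $Y$ which flatten the local unstable and stable manifolds, and Euclidean norms such that $|\xi|$ grows and $|s|$ decays along orbits at a positive exponential rate. Let $O:=\{|\xi|\leq\delta,\ |s|\leq\delta\}$ be small and disjoint from $K$. For $b\in O$ let $\tau(b)\in[0,\infty]$ be the time which the backward orbit takes to reach $\{|s|=\delta\}$. The function $\tau$ is continuous, and it is finite and $C^k$ on the dense set $\{s\neq0\}$.

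Cutting off the $w$-coordinate of $\iota_0$, we find a $C^k$ map $\sigma\colon O\to X$, with values near $\phi$ and with graph in $\Z$, which equals $\iota_0$ near the compact set $K^+\cap O\cap\{|s|=\delta\}$. Take a smooth nondecreasing function $\chi$ with $\chi(t)\leq t$, such that $\chi(t)=t$ for $t\leq0$ and $\chi(t)=1$ for $t\geq2$. On $\{\tau>1\}$ define, for $j\geq1$,
\[
\tau_j:=j+\chi(\tau-j),\qquad\sigma_j(b):=\pi^{\tau_j(b)}\sigma(\Phi^{-\tau_j(b)}b).
\]
By Lemma \ref{contr}, all the orbits involved stay in $\Z$ and near $(o,\phi)$. Since $\tau=i+\tau\circ\Phi^{-i}$ where $\tau\geq i$, we have $\|\sigma_j\|_{C^k}\leq Ce^{\kappa j}$, with $\kappa$ determined by the exponents of $\Phi^{-t}$ and $\pi^t$. In particular, $\kappa$ does not depend on $n$, $\delta$ or $\sigma$.

If $\tau(b)\leq j$, then $\sigma_{j+1}(b)=\sigma_j(b)$. Otherwise these two points are the endpoints of orbits in $\Z$ which lie over the same orbit of $\Phi$ for a time at least $j$. Hence $\|\sigma_{j+1}-\sigma_j\|_{C^0}\leq Ce^{-(\mu_{n+1}-1)j}$. For large $n$, Lemma \ref{interp} yields a $C^{k-1}$ limit $\iota$ with graph in $\Z$, and $\iota(o)=\phi$ by Lemma \ref{contr}. Where $\tau<\infty$ we have $\iota(b)=\pi^{\tau(b)}\sigma(\Phi^{-\tau(b)}b)$. So $\iota$ agrees with $\iota_0$ as required, and it is equivariant on a dense set, hence everywhere.
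\end{proof}

\section{Thickening of invariant manifolds}

Add to $E$ a small smooth function of the $L^2$-distances from the equilibria, constant near each of them. In this way we get a smooth function $\mathcal L$ on $X$ which takes distinct values at distinct equilibria and has negative derivative along the nonconstant orbits in $\A$. A number $c\notin\mathcal L(\mathcal E)$ is called \emph{regular}, and for such $c$ we set
\[
\A^c:=\A\cap\{\mathcal L\geq c\},\qquad K_c:=\A\cap\{\mathcal L=c\}.
\]
By an \emph{invariant manifold} we mean the image $M\subset\mathcal U$ of an equivariant embedding. Thus $\pi$ induces a local flow on $M$. We say that $M$ \emph{covers} $\A^c$ if it contains a neighborhood of $\A^c$ in $\A$. In that case $\Sigma_c:=M\cap\{\mathcal L=c\}$ is, near $K_c$, a hypersurface of $M$ transversal to the flow.

Let $r\geq1$, and let $a$ be a smooth function from $\R$ to the positive definite diagonal $r\times r$ matrices. We denote by $\Phi_a$ the local flow on $M\times\R^r$ given by
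\[
v(t)=\pi^tv(0),\qquad\dot z=-a(\mathcal L(v))z,
\]
and we identify $M$ with $M\times\{0\}$. Our aim is to embed a neighborhood of $\A^c$ in $M\times\R^r$ equivariantly into $X$.

We shall argue by induction on the number of equilibria. In the inductive steps, $c<c'$ are regular, $\phi$ is the only equilibrium with $c<\mathcal L(\phi)<c'$, and
\begin{equation}\label{slab}
K^u:=K_c\cap W^u(\phi),\quad K^s:=K_{c'}\cap W^s(\phi),\quad S:=\{\phi\}\cup\bigcup_{t\geq0}\pi^tK^s.
\end{equation}
These sets are compact, and $S$ shrinks to $\{\phi\}$ as $c'\downarrow\mathcal L(\phi)$.

Germs can be \emph{transported} forward along the orbits in $\A$. The germ at $v$ of an invariant manifold gives a germ at $\pi^tv$, because $D\pi^t$ is injective. The germ at $v$ of an equivariant map $\iota$ on $M\times\R^r$ gives the germ $\pi^t\circ\iota\circ\Phi_a^{-t}$ at $\pi^tv$.

\begin{Lemma}\label{glue}
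Suppose that we are given either
\begin{enumerate}
\item an invariant manifold covering $\A^{c'}$, and one of the same dimension containing a local unstable manifold of $\phi$; or
\item an equivariant germ along $\A^{c'}$ and one at $\phi$, both defined in $M\times\R^r$, where $M$ covers $\A^c$.
\end{enumerate}
Assume that the transport of the first object has the same germ as the second at all points of $S\setminus\{\phi\}$ near $\phi$. Then their germs along $\A^{c'}$ and at $\phi$ extend to an invariant manifold covering $\A^c$, respectively to an equivariant germ along $\A^c$.
\end{Lemma}
\begin{proof}
Every point of $\A^c\setminus W^u(\phi)$ lies on the forward orbit of a point of $\A^{c'}$, so it receives a germ from the first object. The points of $\A^c\cap W^u(\phi)$ receive a germ from the second. Since $\pi^t$ is a homeomorphism of $\A$, the germs which one object gives to nearby points have a common representative.

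We check that the two objects give the same germ at every $v\in\A\setminus W^u(\phi)$ close to $\phi$. Let $O$ be a small ball about $\phi$, and let $v'$ be the point at which the backward orbit of $v$ first meets $\partial O$. As $v\to\phi$, the time from $v'$ to $v$ tends to infinity, so $v'$ approaches $S\cap\partial O$. Equality of germs is an open condition. Hence it holds at $v'$, and by transport at $v$.

Thus $\A^c$ is covered by finitely many open sets $O_i$ carrying representatives whose germs agree at the points of $\A^c$. Take a smaller open cover with $\overline{O_i'}\subset O_i$. The points $u$ at which all the representatives with $u\in\overline{O_i'}$ have the same germ form an open set containing $\A^c$, and on it the representatives fit together.
\end{proof}

Let $M$ be $C^k$ and cover $\A^c$. A \emph{constraint along} a set $K\subset K_c$ is a $C^k$ map $G(v,z,u)$ with values in a finite dimensional space, defined on a neighborhood of $\{(v,0,v)\mid v\in K\}$ in $\Sigma_c\times\R^r\times X$, such that $D_uG$ is onto and $G(v,0,v)=0$ wherever it is defined. We often write $b=(v,z)$. We say that $G$ \emph{implies} $G'$ at $v$ if $\{G=0\}\subset\{G'=0\}$ near $(v,0,v)$.

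\begin{Lemma}\label{merge}
Let $K\subset K_c$ be compact. Let $G_1$ and $G_2$ be constraints along $K$ and $K_c\setminus K$ respectively, and suppose that $G_1$ implies $G_2$ at the points of $K_c\setminus K$ near $K$. Then there is a constraint along $K_c$ which implies $G_1$ at the points of $K$ and $G_2$ at the points of $K_c\setminus K$.
\end{Lemma}
\begin{proof}
Choose compactly supported cutoff functions $\chi_1,\chi_2$ on $\Sigma_c$, with $\chi_1$ supported close to $K$ and $\chi_2$ supported away from $K$, such that near each point of $K_c$ one of them is identically $1$. By compactness, there is a finite dimensional space $F\subset X$ such that $D_uG_i(v,0,v)|_F$ is onto for $v\in K_c\cap\operatorname{supp}\chi_i$, $i=1,2$. Let $\Theta_i(v)$ be a $C^k$ approximation of a right inverse of this map. Solving $G_i(b,u+\Theta_i(v)\lambda_i)=0$ for small $\lambda_i=\lambda_i(b,u)$, we define
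\[
\rho_i(b,u):=u+\chi_i(v)\Theta_i(v)\lambda_i(b,u),\qquad\rho(b,u):=\rho_2(b,\rho_1(b,u)).
\]
Note that $\lambda_i=0$ where $G_i=0$. Near a point where $\chi_2\equiv1$ we have $G_2(b,\rho)=0$. Near a point where $\chi_1\equiv1$ we have $G_1(b,\rho_1)=0$. If that point is not in $K$, then also $G_2(b,\rho_1)=0$, and if it is in $K$, then $\chi_2\equiv0$. In both cases $\rho=\rho_1$. So the values of $\rho$ satisfy the required equations.

Let $P$ be a bounded projection of $X$ onto $F$, and set
\[
G(b,u):=u-\rho(b,u-P(u-v)).
\]
This map takes values in $F$, it vanishes at the points $(v,0,v)$, and $D_uG|_F=I$. If $G(b,u)=0$, then $u$ is a value of $\rho(b,\cdot)$. Hence $G$ is the desired constraint.
\end{proof}

We return to the situation (\ref{slab}), with $M$ covering $\A^c$. For $v\in M$ near $\phi$ or near $K_{c'}$, let $T_c(v)\in\,]0,\infty]$ be the time which the orbit of $v$ takes to reach $\Sigma_c$. By the saddle point property, $T_c$ is continuous, and it is $C^k$ where it is finite. As $v\to\phi$ with $T_c(v)<\infty$, we have $T_c(v)\to\infty$, the orbit up to time $T_c(v)$ stays in $M$ and approaches $W^u(\phi)\cap\A^c$, and its endpoint approaches $K^u$. Since $T_c=i+T_c\circ\pi^i$ where $T_c>i$, the function $T_c$ has an exponent near $\phi$.

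The next lemma pulls a constraint back through the equilibrium. It is the central step of the paper.

\begin{Lemma}\label{key}
Let $k\geq3$ and let $G$ be a constraint along $K_c$. The following holds for every sufficiently large $m$. If $a=\operatorname{diag}(\mu_{m+1},\dots,\mu_{m+r})$ near $\mathcal L(\phi)$, then for every sufficiently large $n$ there is a $C^{k-1}$ tube $\Z$ of order $n$ over $(M\times\R^r,(\phi,0))$ such that:
\begin{enumerate}
\item $(v,0,v)\in\Z$ for $v\in M$ near $\phi$;
\item the tangent space of $\Z$ at $(\phi,0,\phi)$ is given by $P_n\dot u=\dot v+J\dot z$, where $Jz:=\sum_{i=1}^rz_ie_{m+i}$; moreover $T_\phi M\subset P_mX$;
\item if $(v,z,u)\in\Z$ and $T_c(v)<\infty$, then $G(\Phi_a^{T_c(v)}(v,z),\pi^{T_c(v)}u)=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
\emph{Step 1: choice of the controls.} Let $G$ take values in $\R^l$. For $v\in K^u$ and $t\geq1$, the $l$ components of $D_uG(v,0,v)\circ D\pi^t(\pi^{-t}v)$ are functionals of the form (\ref{adjoint}). So they are linearly independent elements of $H^1_0$. For $t=1$, compactness gives a bound for $\D$ on their span which is uniform in $v$. By Lemma \ref{quot}, there is such a bound for all $t\geq1$. Consequently there is $n_0$, with $\mu_{n_0}>0$, such that
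\begin{equation}\label{low}
|P_{n_0}\ell|_{L^2}\geq\tfrac12|\ell|_{L^2}
\end{equation}
for every $\ell$ in any of these spans.

The space $T_\phi M$ is invariant under $e^{-t\Lambda}$, so it is spanned by eigenfunctions. Take $m$ with $T_\phi M\subset P_mX$ and $\mu_{m+1}>\mu_{n_0}+1$. A further lower bound on $m$ will appear in Step 3. Take $n\geq m+r$ with $\mu_{n+1}-1\geq\mu_{m+1}$. Let $O$ be a small open neighborhood of $\phi$, on which the $C^k$ chart (\ref{chart}) is defined and $a\circ\mathcal L$ is constant. Then take $t_0\geq1$ such that $\pi^{-t}K^u\subset O$ for $t\geq t_0$, and set
\[
T:=T_c-t_0,\qquad\tilde K:=\pi^{-t_0}K^u,\qquad\tilde G(b,u):=G(\Phi_a^{t_0}b,\pi^{t_0}u).
\]
Multiply $\tilde G$ by an invertible matrix, $C^k$ in $v$, which makes the components of $R(v):=D_u\tilde G(v,0,v)$ nearly $L^2$-orthonormal for $v\in\tilde K$. By (\ref{low}), there is then a $C^k$ family of linear maps $\Theta(v)\colon\R^l\to P_{n_0}X$, defined for $v\in M$ near $\tilde K$, such that $\|\Theta(v)\|\leq3$ and
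\begin{equation}\label{theta}
\|R(v)\|_{L^2\to\R^l}\leq2,\qquad\|R(v)\Theta(v)-I\|\leq\tfrac18\qquad(v\in\tilde K).
\end{equation}

\emph{Step 2: solution of the constraint.} Let $(v,z,w)\in M\times\R^r\times Q_nX$ be close to $(\phi,0,0)$, with $T=T(v)<\infty$. Then $\pi^tv\in O$ for $0\leq t\leq T$. For $\lambda\in\R^l$ with $|\lambda|\leq e^{-(\mu_{n_0}+1)T}$, define $u$ by
\[
\y_n(u)=\y_n(v)+Jz+e^{T\Lambda}\Theta(\pi^Tv)\lambda,\qquad Q_n(u-\phi)=w.
\]
As long as $t\leq T$ and $\pi^tu$ stays near $\phi$, we have
\begin{equation}\label{diff}
\y_n(\pi^tu)-\y_n(\pi^tv)=e^{-t\Lambda}Jz+e^{(T-t)\Lambda}\Theta(\pi^Tv)\lambda.
\end{equation}
The right hand side has norm at most $|z|+3e^{-T}$. By Lemma \ref{contr} for the standard tube, $\pi^tu$ therefore stays near $\phi$ up to time $T$. The same lemma and (\ref{diff}) give
\begin{equation}\label{est0}
\|\pi^Tu-\pi^Tv\|\leq Ce^{-\mu_{m+1}T}\qquad\text{if }\lambda=0.
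\end{equation}
They also give $\partial_\lambda\y_n(\pi^Tu)=\Theta(\pi^Tv)$ and $\|\partial_\lambda Q_n\pi^Tu\|\leq3\epsilon$, where $\epsilon$ can be made arbitrarily small by the choice of $O$. Since the chart (\ref{chart}) is tangent to the identity, we can choose $O$, before $t_0$, so that
\begin{equation}\label{est1}
\|\partial_\lambda\pi^Tu-\Theta(\pi^Tv)\|\leq\tfrac1{16},
\end{equation}
both as a map into $X$ and as a map into $L^2$.

Put $\Psi(v,z,w,\lambda):=\tilde G(\Phi_a^T(v,z),\pi^Tu)$. As $(v,z,w)\to(\phi,0,0)$, the argument of $\tilde G$ approaches $\{(v',0,v')\mid v'\in\tilde K\}$, uniformly in $\lambda$. Its $z$-component is $O(e^{-\mu_{m+1}T})$, and $\tilde G(\pi^Tv,0,\pi^Tv)=0$. By (\ref{theta}), (\ref{est0}) and (\ref{est1}), near $(\phi,0,0)$ we obtain
\[
|\Psi(v,z,w,0)|\leq Ce^{-\mu_{m+1}T},\qquad\|\partial_\lambda\Psi-I\|\leq\tfrac12.
\]
By the contraction principle, the equation $\Psi=0$ has exactly one solution $\lambda(v,z,w)$ in the ball under consideration, and $|\lambda|\leq2Ce^{-\mu_{m+1}T}$. Define
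\[
\eta(v,z,w):=e^{T\Lambda}\Theta(\pi^Tv)\lambda(v,z,w)\ \text{ if }T(v)<\infty,\qquad\eta(v,z,w):=0\ \text{ otherwise}.
\]
In particular, $\eta=0$ if $K^u$ is empty.

\emph{Step 3: smoothness.} Where $T<\infty$, the map $\eta$ is $C^k$ and
\[
|\eta|\leq Ce^{-(\mu_{m+1}-\mu_{n_0})T}.
\]
We claim that it has an exponent $\kappa$ which does not depend on $m$, $n$, $a$ or $t_0$. Indeed, $\Psi$ and $\eta$ are built from two groups of maps. The first consists of $T$, $\pi^T$ and $e^{T\Lambda}|_{P_{n_0}X}$, whose exponents were fixed before $m$. The second consists of $\tilde G$, $\Theta$, $J$, the chart (\ref{chart}) and its inverse, and $T\mapsto e^{-Ta(\mathcal L(\phi))}$. These have bounded derivatives, so they affect only the constants. As $\|(\partial_\lambda\Psi)^{-1}\|\leq2$, the claim follows.

Let $\chi$ be smooth, equal to $1$ on $]-\infty,0]$ and to $0$ on $[1,\infty]$. The maps $\chi(T-j)\eta$ are $C^k$ on a fixed neighborhood of $(\phi,0,0)$, and each of them vanishes near that point. If $m$ is large enough, they satisfy the assumptions of Lemma \ref{interp}. Hence $\eta$ is $C^{k-1}$ and $D\eta(\phi,0,0)=0$. We define
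\[
\Z:=\{(v,z,u)\mid\y_n(u)=\y_n(v)+Jz+\eta(v,z,Q_n(u-\phi))\}.
\]
By the implicit function theorem $\Z$ has the form (\ref{tube}), and (2) holds. Property (3) holds by construction. Property (1) holds because $\lambda=0$ solves $\Psi=0$ when $z=0$ and $w=Q_n(v-\phi)$.

It remains to check invariance. This is clear where $T=\infty$. Where $T<\infty$, moving along the orbit for a time $t$ replaces $T$ by $T-t$ and leaves the argument of $\tilde G$ unchanged. By (\ref{diff}), the same $\lambda$ solves the equation at the new point, and it lies in the corresponding ball, which is larger. By uniqueness, the new point is in $\Z$.
\end{proof}

\begin{Prop}\label{thick}
Let $c$ be regular, let $\A^c$ contain $q$ equilibria, and let $k\geq2q+2$. Let $M$ be a $C^k$ invariant manifold covering $\A^c$, let $G$ be a $C^k$ constraint along $K_c$, and let $a_0$ be a positive definite diagonal $r\times r$ matrix. Then there are a function $a$, equal to $a_0$ near $c$, and a $C^{k-2q}$ embedding $\iota$ of a neighborhood of $\A^c$ in $M\times\R^r$ into $X$, equivariant for $\Phi_a$, such that
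\[
\iota(v,0)=v\quad(v\in\A),\qquad G(b,\iota(b))=0\quad(b\in\Sigma_c\times\R^r)
\]
on this neighborhood.
\end{Prop}
\begin{proof}
We use induction on $q$. If $q=0$, then $\A^c$ is empty. Otherwise, let $\phi$ be the equilibrium in $\A^c$ with the least value of $\mathcal L$. Take $m$ as in Lemma \ref{key}, and let $a$ equal $a_0$ near $c$ and $a_1:=\operatorname{diag}(\mu_{m+1},\dots,\mu_{m+r})$ near $[\mathcal L(\phi),\infty[$. The rest point $(\phi,0)$ of $\Phi_a$ is hyperbolic and is not a source. Take a tube $\Z$ from Lemma \ref{key} whose order is so large that Proposition \ref{lift} applies in class $C^{k-2q+1}$. Then take $c'$ so close to $\mathcal L(\phi)$ that $S$ lies in the region where $\Z$ is defined and has the stated properties.

On $\Sigma_{c'}\times\R^r\times X$, the equation (\ref{tube}) of $\Z$ is a $C^{k-1}$ constraint $G_1$ along $K^s$. The map
\[
G_2(b,u):=G(\Phi_a^{T_c(v)}b,\pi^{T_c(v)}u)
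\]
is a constraint along $K_{c'}\setminus K^s$, because $D\pi^t$ has dense range. By Lemma \ref{key}(3), $G_1$ implies $G_2$ at the points of $K_{c'}\setminus K^s$ near $K^s$. Let $G'$ be the $C^{k-1}$ constraint along $K_{c'}$ given by Lemma \ref{merge}. Apply the induction hypothesis to $c'$, $G'$ and $a_1$, and redefine $a$ on $[c',\infty[$ accordingly. We obtain a $C^{k-2q+1}$ germ $\iota_0$ along $\A^{c'}$.

Since $G'$ implies $G_1$ and $\Z$ is invariant, the transport of $\iota_0$ along the forward orbits of $K^s$ has its graph in $\Z$. Proposition \ref{lift} and Lemma \ref{glue} extend $\iota_0$ to an equivariant $C^{k-2q}$ germ $\iota$ along $\A^c$, whose graph near $(\phi,0)$ lies in $\Z$. The identity $G(b,\iota(b))=0$ holds near the points of $K_c\setminus K^u$ because $G'$ implies $G_2$. It holds near the points of $K^u$ by Lemma \ref{key}(3).

The identity $\iota(v,0)=v$ propagates along forward orbits, so it holds on $\A\setminus W^u(\phi)$. If $v$ is on the local unstable manifold, then $(v,0,v)$ and $(v,0,\iota(v,0))$ have infinite backward orbits in $\Z$ over the same orbit of $\Phi_a$. By Lemma \ref{contr} they coincide. So the identity holds on $W^u(\phi)$ as well.

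By Lemma \ref{key}(2), $D\iota(\phi,0)$ is injective. So is $D\iota$ along $\A^{c'}$. By equivariance and the injectivity of $D\pi^t$, the map $\iota$ is an immersion at every point of $\A^c$. Being injective on this compact set, it is an embedding of a neighborhood.
\end{proof}

\begin{Rem}\label{keep}
The image $M'$ of $\iota$ is an invariant manifold covering $\A^c$. At an equilibrium $\phi\in\A^c$, the differential of $\iota$ conjugates the linearized flows. Hence every eigenvalue of $A_\phi$ on $T_\phi M$ occurs on $T_\phi M'$ with at least the same multiplicity.
\end{Rem}

\section{An invariant manifold containing the attractor}

\begin{Prop}\label{global}
For all $k\geq2$, all $\bar\mu>0$ and all regular $c$, there is a $C^k$ invariant manifold $M$ covering $\A^c$ such that:
\begin{enumerate}
\item the bundle $TM$ is trivial over $\A^c$;
\item for every equilibrium $\phi\in\A^c$, the space $T_\phi M$ contains all eigenfunctions of $A_\phi$ with eigenvalue at most $\bar\mu$.
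\end{enumerate}
\end{Prop}
\begin{proof}
We use induction on the number $q$ of equilibria in $\A^c$, for all $k$ at once. There is nothing to prove if $q=0$. Otherwise we use the notation (\ref{slab}). Put $k':=k+2q$, and let $M$ be a $C^{k'}$ manifold which satisfies the statement for $c'$. Let $m:=\dim M$, and let $\alpha(v)\colon\R^m\to T_vM$, $v\in\A^{c'}$, be a continuous frame. Take the functions $y_j$ of class $C^{k'}$, and extend each of them to a neighborhood of $S$ by the formula $y_j=e^{\mu_jt}y_j\circ\pi^t$. If $K^s$ or $\A^{c'}$ is empty, the corresponding requirements below are void.

\emph{Step 1: there is $n$, with $\mu_n>0$, such that $\y_n$ is injective on $S$ and $D\y_n$ is injective on $T_vM$ for $v\in K^s$.} By (\ref{secant}) and compactness, $\D$ is bounded by some $C_0$ on the differences of distinct points of $S$ and on the nonzero vectors of these tangent spaces. By Lemma \ref{quot}, the corresponding solutions of (\ref{lin}) decay no faster than $e^{-(C_0+3B)t}$. On the other hand, if $\y_n$ takes the same value at the two points, or if $D\y_n$ annihilates the vector, then the solution is $O(e^{-(\mu_{n+1}-1)t})$, by Lemma \ref{contr} for the standard tube. For large $n$ this is impossible.

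\emph{Step 2: the higher modes as functions of $\y_n$.} Write $b\in\R^n$ as $(b_u,b_s)$, according to the sign of the eigenvalues, and let $\mathcal O:=\{|b_s|=1\}$. Every $b$ with $b_s\neq0$ can be written uniquely, and smoothly, as $b=e^{-\tau(b)\Lambda}\omega(b)$ with $\omega(b)\in\mathcal O$. Distinct points of $K^s$ lie on distinct orbits, and $\Sigma_{c'}$ is transversal to the flow. So Step 1 shows that $\omega\circ\y_n$ embeds a neighborhood of $K^s$ in $\Sigma_{c'}$ into $\mathcal O$. Therefore, for each $j$, there is a compactly supported $C^{k'}$ function $\psi_j^0$ on $\mathcal O$ such that
\[
\psi_j(b):=e^{-\mu_j\tau(b)}\psi_j^0(\omega(b))
\]
satisfies $y_j=\psi_j\circ\y_n$ on $\Sigma_{c'}$ near $K^s$. Since $\psi_j(b)=e^{-\mu_jt}\psi_j(e^{t\Lambda}b)$, the derivatives of $\psi_j$ of order at most $k'$ are $O(e^{(k'\mu_n-\mu_j)\tau})$ as $\tau\to\infty$. If $\mu_j>k'\mu_n$, the extension of $\psi_j$ by zero is therefore $C^{k'}$ on $\R^n$.

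Fix $N>n+m$ with $\mu_N>\max\{\bar\mu,k'\mu_n\}$. Then fix $n'>N$ so large that Proposition \ref{lift} applies, in class $C^{k+1}$, to the tubes of order $n'$ over the linear flow on $\R^N$. Define $\psi\colon\R^N\to\R^{n'}$ by
\[
\psi(b):=(b,\psi_{N+1}(P_nb),\dots,\psi_{n'}(P_nb)).
\]
This map commutes with $e^{-t\Lambda}$, so $\Z:=\{(b,u)\mid\y_{n'}(u)=\psi(b)\}$ is such a tube.

\emph{Step 3: the new directions.} Let $r:=N-m$. For $v\in K^s$, the map $D\y_N(v)\alpha(v)\colon\R^m\to\R^N$ remains injective after composition with $P_n$. Hence the segment joining it to the constant injection onto the coordinates $n+1,\dots,n+m$ consists of injective maps. The group $GL(N)$ is a fibre bundle over the space of such maps. Lifting the homotopy, we find maps $\gamma(v)\colon\R^r\to\R^N$ such that
\begin{equation}\label{frame}
v\mapsto\big(D\y_N(v)\alpha(v),\gamma(v)\big)
\end{equation}
is a map $K^s\to GL(N)$ homotopic to a constant. By approximation, we may take $\gamma$ of class $C^{k'}$ on a neighborhood of $K^s$ in $\Sigma_{c'}$.

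\emph{Step 4: passing the equilibrium.} By Step 2 and the density of the range of $D\pi^t$,
\[
G(v,z,u):=\y_{n'}(u)-\psi\big(\y_N(v)+\gamma(v)z\big)
\]
is a constraint along $K^s$. By Lemma \ref{merge}, with $G_2$ the map into the zero space, it is implied by a constraint along $K_{c'}$. Proposition \ref{thick} now gives a $C^{k+1}$ embedding $\iota$, whose image $M'$ is an $N$-dimensional invariant manifold covering $\A^{c'}$.

On $\Sigma_{c'}\times\R^r$, near $K^s$, we have $\y_N(\iota(v,z))=\y_N(v)+\gamma(v)z$. Taking into account the direction of the flow, we get
\[
D(\y_N\circ\iota)(v,0)=\big(D\y_N(v)|_{T_vM},\gamma(v)\big),\qquad v\in K^s,
\]
which is invertible. Thus $\y_N$ is a local chart of $M'$ at the points of $K^s$, and $\y_{n'}=\psi\circ\y_N$ on $M'$ near these points. Both properties are preserved by transport along $S\setminus\{\phi\}$. By Step 1, $\y_N$ is a homeomorphism of $S$ onto its image. So the inverses of these charts form an equivariant germ along $\y_N(S)\setminus\{0\}$ which satisfies the assumptions of Proposition \ref{lift}, with $K=\y_N(K^s)$.

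Let $\iota_\phi$ be the resulting equivariant $C^k$ map, defined near $0\in\R^N$. Its graph lies in $\Z$, so $\y_N\circ\iota_\phi$ is the identity and $\iota_\phi$ is an embedding. It maps the unstable subspace into the local unstable manifold of $\phi$. As the dimensions agree, its image contains a neighborhood of $\phi$ in that manifold. By Lemma \ref{glue}, $M'$ and the image of $\iota_\phi$ fit together into a $C^k$ invariant manifold $M''$ covering $\A^c$. The eigenvalues of $\Lambda$ on $T_\phi M''$ are $\mu_1,\dots,\mu_N$. Together with Remark \ref{keep}, this proves (2).

\emph{Step 5: the frame.} The map $D\iota\circ(\alpha\oplus I)$ is a frame of $TM''$ over $\A^{c'}$, and over $K^s$ its image under $D\y_N$ is (\ref{frame}). Being homotopic to a constant, (\ref{frame}) extends to a continuous map $\A^{c'}\to GL(N)$. Multiplying by the inverse of this extension, we get a frame which equals $(D\y_N|_{TM''})^{-1}$ over $K^s$. The latter formula extends the frame to the compact set $\A^{c'}\cup S$, and it extends further to a neighborhood of this set in $\A^c$. As $t\to\infty$, the compact sets $\pi^{-t}\A^c$ decrease to a subset of $\A^{c'}\cup S$, so for large $t$ they lie in this neighborhood. Transporting the frame by $D\pi^t$, we obtain (1).
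\end{proof}

\section{Exponential tracking}

The manifold just constructed need not be normally hyperbolic, so tracking does not follow from the usual theory. We derive it from Lemma \ref{quot}.

\begin{Prop}\label{track}
Let $\mu>0$ and $\bar\mu>\mu+8B$. Let $\M\supset\A$ be a $C^2$ invariant manifold which has property (2) of Proposition \ref{global} at all equilibria. Then there are a neighborhood $\mathcal V$ of $\A$ and a constant $C$ such that for every $u\in\mathcal V$ there is $v\in\M$ with
\begin{equation}\label{tracking}
\|\pi^tu-\pi^tv\|\leq Ce^{-\mu t}\dist(u,\M),\qquad t\geq0.
\end{equation}
\end{Prop}
\begin{proof}
The set $\mathcal C:=\{\ell\mid|\ell|_{L^2}=1,\ \D(\ell)\leq\mu+5B\}$ is compact in $L^2$. We claim that no $\ell\in\mathcal C$ is orthogonal to a space $T_v\M$ with $v\in\A$. Otherwise, the functions $\ell_t$ of (\ref{adjoint}) would be orthogonal to $T_{\pi^{-t}v}\M$ and would satisfy $\D(\ell_t)\leq\mu+7B$. Now $\pi^{-t}v$ tends to an equilibrium $\phi$, and a subsequence of $\ell_t/|\ell_t|_{L^2}$ converges in $L^2$ to a unit vector $\ell_\infty$ orthogonal to $T_\phi\M$. The quadratic form of $A_\phi$ at $\ell_\infty$ is at least $\bar\mu$ and at most $\mu+8B$, a contradiction. By compactness, there is $\theta>0$ such that the orthogonal projection of any $\ell\in\mathcal C$ onto $T_v\M$ has $L^2$-norm at least $\theta$, for all $v$ in a compact neighborhood of $\A$ in $\M$.

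Let $u$ be close to $\A$. Since $\M$ is locally compact, it has a point $\bar v$ nearest to $u$, and $\bar v$ is close to $\A$. Parametrize $\M$ near $\bar v$ by $v(\xi)$, $\xi\in T_{\bar v}\M$, so that $\|v(\xi)-\bar v-\xi\|=o(|\xi|_{L^2})$, uniformly in $\bar v$.

Fix $T>0$. Let $F$ be the span of the eigenfunctions of $A$ with eigenvalue at most $\mu+3B$. Let $U_\xi$ be the evolution operator of (\ref{lin}) from time $0$ to time $T$ for the pair $u,v(\xi)$, and put $F_\xi:=U_\xi^*F$. By Lemma \ref{quot}, $F_\xi$ has the same dimension as $F$, and its unit vectors belong to $\mathcal C$. So the orthogonal projection $\Pi_\xi$ onto $F_\xi$ depends continuously on $\xi$ and maps $T_{\bar v}\M$ onto $F_\xi$. The right inverse of least norm, $R_\xi\colon F_\xi\to T_{\bar v}\M$, has norm at most $1/\theta$. If $u$ is close enough to $\A$, the continuous map
\[
\xi\mapsto R_\xi\Pi_\xi\big(u-v(\xi)+\xi\big)
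\]
sends the ball $\{|\xi|_{L^2}\leq2|u-\bar v|_{L^2}/\theta\}$ into itself, whatever $T$ is. By Brouwer's theorem it has a fixed point $\xi$. Applying $\Pi_\xi$, we see that $u-v(\xi)$ is orthogonal to $F_\xi$.

Let $h(t):=\pi^tu-\pi^tv(\xi)$. Then $h(T)$ is orthogonal to $F$. Unless $h=0$, we get $\D(h(T))\geq\mu+3B$, and Lemma \ref{quot} gives $\D(h(t))\geq\mu+B$ for $t\leq T$. In either case
\[
|h(t)|_{L^2}\leq e^{-\mu t}|h(0)|_{L^2}\quad(0\leq t\leq T),\qquad\|h(0)\|\leq C\|u-\bar v\|.
\]
Let $T\to\infty$ along a sequence for which the fixed points converge. By (\ref{smoothing}), the limit satisfies (\ref{tracking}).
\end{proof}

We can now state and prove the main result.

\begin{Theorem}\label{main}
Let $\Omega\subset\R^d$ be any bounded open set, and assume Hypotheses \ref{h1}, \ref{h2} and \ref{h3}. For every integer $k\geq2$ and every $\mu>0$ there are an integer $N$ and a $C^k$ submanifold $\M\subset X$, diffeomorphic to $\R^N$, such that:
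\begin{enumerate}
\item $\A\subset\M$ and $\pi^t\M\subset\M$ for all $t\geq0$;
\item on $\M$, equation (\ref{eq}) is an ordinary differential equation with a $C^{k-1}$ vector field;
\item there are a neighborhood $\mathcal V$ of $\A$ and a constant $C$ such that every $u\in\mathcal V$ satisfies (\ref{tracking}) for some $v\in\M$.
\end{enumerate}
Every bounded subset of $X$ enters $\mathcal V$ in finite time. Hence $\M$ is an inertial manifold, and it tracks all solutions at the rate $e^{-\mu t}$, uniformly on bounded sets.
\end{Theorem}
\begin{proof}
Apply Proposition \ref{global} with $c<\min_\A\mathcal L$, with $\bar\mu>\mu+8B$ and with smoothness $k+2\#\mathcal E$. To the resulting manifold $M$ apply Proposition \ref{thick} with $r=5$. There is no constraint, as $K_c$ is empty. Let $M_0$ be the intersection of $M$ with a small open positively invariant neighborhood of $\A$. It is relatively compact in $M$, hence positively invariant. Since $|z|$ decreases along the orbits of $\Phi_a$, the manifold
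\[
\M:=\iota\big(M_0\times\{|z|<\epsilon\}\big)
\]
satisfies (1) and (2) for small $\epsilon$. It satisfies (3) by Remark \ref{keep} and Proposition \ref{track}.

To identify $\M$, we show that $M_0$ is contractible. Being a submanifold, $M_0$ is a retract of a neighborhood in $X$. A continuous map $\sigma$ from a sphere into $M_0$ extends to a map from the ball into $X$, and for large $t$ the semiflow carries this extension into that neighborhood. So $\pi^t\circ\sigma$ is null-homotopic in $M_0$, and so is $\sigma$. Thus $M_0$ is connected with trivial homotopy groups, hence contractible. By a theorem of Stallings \cite{St}, a product of two contractible open manifolds of positive dimension is diffeomorphic to a Euclidean space if its dimension is at least five.
\end{proof}

\begin{Rem}
The closure of $\M$ is a compact subset of a $C^1$ submanifold of $H^1_0(\Omega)$, on which the $L^2$ and $H^1$ distances are equivalent. So $\D$ is bounded on the secants and tangent vectors of $\M$. It follows that the projection onto sufficiently many eigenfunctions of $-\Delta$ embeds $\M$. Thus, on $\M$, the high Fourier modes are $C^k$ functions of finitely many low ones.
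\end{Rem}

\section{Dissipative equations: generic existence}

We now fix $\Omega$ and $f$, and regard $\beta$ and $g$ as parameters.

\begin{Hyp}\label{h4}
$f(x,u)/u\to-\infty$ as $|u|\to\infty$, uniformly in $x\in\Omega$.
\end{Hyp}

Under Hypotheses \ref{h1} and \ref{h4}, comparison with spatially constant super- and subsolutions gives an absorbing ball in $L^\infty$, and smoothing gives a compact absorbing set in $X$. So Hypothesis \ref{h2} holds for all $\beta$ and $g$. Generic hyperbolicity is classical (see \cite{BV}). To remove the resonances, we use the fact that a translation of the spectrum changes the left hand side of (\ref{nonres}).

\begin{Theorem}\label{generic}
Let $\Omega\subset\R^d$ be any bounded open set, and assume Hypotheses \ref{h1} and \ref{h4}. Then the conclusions of Theorem \ref{main} hold:
\begin{enumerate}
\item for all $(\beta,g)$ in a residual subset of $L^\infty(\Omega)\times L^\infty(\Omega)$;
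\item for any given $\beta$ and all $g$ in a residual subset of $L^\infty(\Omega)$, provided that $\partial_{uu}f\neq0$ almost everywhere in $\Omega\times\R$.
\end{enumerate}
In particular, (2) applies to $f(x,u)=\lambda(u-u^3)$ for every $\lambda>0$.
\end{Theorem}
\begin{proof}
Let $Z:=A^{-1}L^\infty(\Omega)$, with the norm $|Au|_{L^\infty}$. It is compactly embedded in $L^\infty$. The map $\mathcal F_\beta\colon Z\to L^\infty$, $u\mapsto Au+\beta u-f(\cdot,u)$, is smooth and Fredholm of index zero. By the maximum principle it is proper, locally uniformly in $\beta$. Its regular values are dense, by the Sard-Smale theorem \cite{Sm}. Separability is not needed here, since by properness the local form of that theorem has to be applied only finitely many times. The set $\mathcal G$ of pairs $(\beta,g)$ such that $g$ is a regular value of $\mathcal F_\beta$ is open. Near each of its points, the equilibria form finitely many smooth branches.

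Fix the indices in (\ref{nonres}), and let $\rho$ denote its left hand side. The set of parameters in $\mathcal G$ for which $\rho\neq0$ at all equilibria is open. There are countably many choices of indices. By Baire's theorem it is therefore enough to show that, along a branch, $\rho$ cannot vanish on a nonempty open set of parameters.

(1) If $\phi$ is an equilibrium for $(\beta,g)$, then it is also one for $(\beta+s,g+s\phi)$, $s\in\R$. All eigenvalues are shifted by $s$, so $\rho$ changes by $(1-q)s$, which is nonzero for $s\neq0$.

(2) A branch is now a local inverse of $\mathcal F_\beta$. So suppose that $\rho$, computed for the operator $A+\beta-\partial_uf(\cdot,u)$, vanishes for all $u$ in a nonempty open subset of $Z$. The function $A^{-1}1$ is positive in $\Omega$. By Fubini's theorem, after adding a suitable small multiple of it to $u$, we may assume that $\partial_{uu}f(x,u(x))\neq0$ for almost every $x$. Then we can choose $h\in C_c^\infty(\Omega)$ so that $W:=-\partial_{uu}f(\cdot,u)h$ is as close to $1$ in $L^2$ as we wish. By first order perturbation theory, the right derivative at $s=0$ of the $j$th eigenvalue corresponding to $u+sh$ equals $\int_\Omega W\varphi^2$, for some normalized eigenfunction $\varphi$ belonging to that eigenvalue. Only finitely many eigenspaces occur in $\rho$, and they consist of bounded functions. So all these derivatives are close to $1$, and the right derivative of $\rho$ is close to $1-q\neq0$. This is a contradiction.
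\end{proof}

\begin{Rem}
In contrast with the dimension estimates of \cite{Pr}, one cannot expect inertial manifolds on general unbounded domains. Let $\Omega=\R^3$, $\beta=1$, $g=0$ and $f(x,u)=\lambda\chi(x)(u^2-u^3)$, where $\chi\geq0$ is a nonzero test function. By \cite[Section 6]{Pr} there is a finite dimensional global attractor in $H^1(\R^3)$. For large $\lambda$ the energy takes negative values, so the attractor is a connected set which contains $0$ and some other point. A positively invariant finite dimensional $C^1$ manifold containing it would have at $0$ a nonzero tangent space invariant under $e^{t(\Delta-1)}$. This is impossible, because $\Delta$ has no eigenfunctions in $L^2(\R^3)$.
\end{Rem}

\end{document}
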